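# Subgaussian tails for quotient spaces of $L_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\xi$ be uniformly distributed on the unit ball of a finite dimensional quotient of a subspace of $L_p$, where $2\le p<\infty$. We prove that in every direction $\theta$
$$\mathbb E\,e^{\langle\theta,\xi\rangle}\ \le\ \exp\Big(\frac{p-1}{2}\,\mathbb E\langle\theta,\xi\rangle^2\Big).$$
For $1<p<2$ these balls are uniformly $\psi_p$. Both statements extend to the Schatten classes, and they have analogues for all Banach lattices of nontrivial type after renorming. The same method shows that $e^{-V}$ is subgaussian for every convex polynomial $V$, with a sharp constant depending only on the degree. The proofs rescale the drift in the Boué–Dupuis formula.

## Introduction

Junge [J] proved the hyperplane conjecture for quotients of $L_p$, $p>1$, and for quotients of subspaces of a Banach lattice not containing $\ell_1^n$'s uniformly. His proof compares linear functionals on a convex body with Gaussian variables. The hyperplane conjecture is now a theorem for all convex bodies [KL], and so is the Kannan–Lovász–Simonovits conjecture [BKL], [BK]. These general results do not decide whether the linear functionals really have Gaussian tails, since the unit ball of $\ell_1^n$ allows nothing better than exponential decay.

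Call a centered random vector $X$ in $\mathbb R^n$ *$\psi_\alpha$ with constant $b$* if
$$\|\langle\theta,X\rangle\|_k\le b\,k^{1/\alpha}\,\|\langle\theta,X\rangle\|_2\qquad(\theta\in\mathbb R^n,\ k\ge2).$$
The same term is used for a symmetric convex body on which $X$ is uniformly distributed.

**Tail problem:** *For which Banach spaces are the unit balls of all finite dimensional subspaces and quotients $\psi_2$, or $\psi_\alpha$ for some $\alpha>1$, with a common constant?*

Bourgain [Bou] showed that the $\psi_2$ property implies the hyperplane inequality. By a recent theorem [O], conjectured in [Bi], it even implies a dimension free logarithmic Sobolev inequality. The standard examples are the balls of $\ell_p^n$, $p\ge2$, which are treated by means of independent random variables [BGMN]. The results we know for wider classes provide only some subgaussian directions; see [P] for zonoids, [KM] for uniformly convex bodies and [LM] for arbitrary convex bodies.

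The difficulty is that the property is not an isomorphic invariant. The double cone over a Euclidean ball is within distance $\sqrt2$ of an ellipsoid, but its axial marginal is asymptotically two-sided exponential. Even a quadratic modulus of convexity does not help: Klartag and E. Milman [KM] construct such bodies with isotropic diameter of order $n$. We solve the problem for $L_p$, for the Schatten classes $S_p$ and, up to renorming, for Banach lattices.

**Theorem 1.** *Let $F$ be a finite dimensional quotient of a subspace of $L_p$ or of $S_p$, and let $\xi$ be uniformly distributed on its unit ball $B_F$.*

*i) If $2\le p<\infty$, then for all $\theta\in F^*$*
$$\mathbb E\,e^{\langle\theta,\xi\rangle}\le\exp\Big(\frac{p-1}2\,\mathbb E\langle\theta,\xi\rangle^2\Big).$$
*In particular $B_F$ is $\psi_2$ with constant $c\sqrt p$.*

*ii) If $1<p<2$, then $B_F$ is $\psi_p$ with a constant depending only on $p$.*

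The order $\sqrt p$ in i) and the exponent $p$ in ii) are best possible. The commutative case is a special case of

**Theorem 2.** *Let $1<r\le2\le s<\infty$ and let $Y$ be a Banach lattice which is $r$-convex and $s$-concave with constants one. Then the unit ball of every finite dimensional quotient of a subspace of $Y$ is $\psi_r$ with a constant depending only on $r$ and $s$. If $r=2$, the inequality of Theorem 1 i) holds with $s-1$ in place of $p-1$.*

Junge found that the type index of a lattice of finite cotype can be read off from volume ratios with respect to sections of $L_p$. It can also be read off from the tails of linear functionals.

**Theorem 3.** *For an infinite dimensional Banach lattice $Y$ the following are equivalent.*

*i) $Y$ does not contain $\ell_1^n$'s uniformly.*

*ii) For some $\alpha>1$ and some equivalent lattice norm, the unit balls of all finite dimensional quotients of subspaces are $\psi_\alpha$ with a common constant.*

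*iii) For some $\alpha>1$ and some equivalent norm, the unit balls of all finite dimensional subspaces are $\psi_\alpha$ with a common constant.*

*In this case the supremum of the admissible $\alpha$, in ii) as well as in iii), equals $p_Y=\sup\{p: Y\text{ has type }p\}$.*

The method needs neither symmetry nor a representation by functions. For instance, it gives

**Theorem 4.** *Let $V$ be a convex polynomial of degree $d$ on $\mathbb R^n$ with $\int e^{-V}<\infty$, and let $X$ have density proportional to $e^{-V}$. Then for all $\theta\in\mathbb R^n$*
$$\mathbb E\,e^{\langle\theta,X-\mathbb EX\rangle}\le\exp\Big(\frac{d(d+2)}{16}\,\operatorname{Var}\langle\theta,X\rangle\Big).$$
*The constant is best possible for every even $d$.*

Together with [O], Theorems 1, 2 and 4 yield dimension free logarithmic Sobolev inequalities (Corollary 2.3). The four theorems themselves use none of [KL], [BKL], [BK], [O]. The endpoint $p=\infty$ for quotients is not covered: we do not decide whether all zonoids are uniformly $\psi_2$.

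The idea is as follows. The entropy needed to move the barycenter of $e^{-V}$ can be written as a kinetic term plus an averaged Bregman divergence of $V$. The kinetic term is exactly quadratic in the displacement. Therefore any pointwise scaling inequality for the Bregman divergence is inherited, without loss, by the Laplace transform.

Cordero-Erausquin [C] obtained a similar splitting of the entropy with the Brenier map. Its Jacobian term grows only linearly, which is why we use Brownian drifts instead. Proving convexity inequalities by combining drifts goes back to Borell [Bor]; see also [CM] and [Ch].

Section 1 contains the transfer principle and the pointwise inequalities. The theorems are deduced in Section 2.

## Preliminaries

All spaces are real, and complex Schatten classes are regarded as real spaces. The letters $c,c_0$ denote positive universal constants, and $|\cdot|$ is the Euclidean norm or the lattice modulus. For a convex, Gateaux differentiable function $V$ on a Banach space we put
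$$D_V(x,u)=V(x+u)-V(x)-V'(x)u .$$
This Bregman divergence is nonnegative, convex in $u$, and zero for $u=0$. For $\kappa,C\ge1$ and $1<r\le 2$ we consider two conditions, required for all $x,u$ and $0<t<1$:
$$D_V(x,tu)\le\kappa\Big(\frac t{1-t}\Big)^2D_V(x,u),\tag{$Q_\kappa$}$$
$$D_V(x,tu)\le C\,t^r\,D_V(x,u).\tag{$P_{r,C}$}$$
Both involve only the restrictions of $V$ to two dimensional subspaces.

A function $V$ on $\mathbb R^n$ is *superlinear* if $V(x)/|x|\to\infty$ as $|x|\to\infty$. If $X$ has density proportional to $e^{-V}$, we write
$$L_V(\theta)=\log\mathbb E\,e^{\langle\theta,X-\mathbb EX\rangle}.$$
By Borell's lemma there is $c_0>0$ such that $\log\mathbb Ee^{\pm c_0Z}\le1$ for every log-concave random variable $Z$ with mean zero and variance one.

Let $(\beta_\tau)_{0\le\tau\le T}$ be a Brownian motion in $\mathbb R^n$. Let $\mathcal H$ be the Hilbert space of progressively measurable processes $v$ with $\mathbb E\int_0^T|v_\tau|^2d\tau<\infty$. We use the formula of Boué–Dupuis and Borell for continuous functions $f$ which are bounded below and grow at most quadratically ([BD], [Bor]; for this form see [CM, Lemma 2.3] or [L, Lemma 2]):
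$$-\log\mathbb E\,e^{-f(\beta_T)}=\inf_{v\in\mathcal H}\ \mathbb E\Big[f\Big(\beta_T+\int_0^Tv_\tau\,d\tau\Big)+\frac12\int_0^T|v_\tau|^2d\tau\Big].\tag{$*$}$$

A Banach lattice is $r$-convex and $s$-concave with constants one if
$$\big\|(|x|^r+|y|^r)^{1/r}\big\|^r\le\|x\|^r+\|y\|^r,\qquad \big\|(|x|^s+|y|^s)^{1/s}\big\|^s\ge\|x\|^s+\|y\|^s .$$
For $1<r\le2\le s<\infty$ such a lattice is uniformly convex and uniformly smooth [LT, 1.f.1]. A lattice of type $p>1$ is $r$-convex for every $1<r<p$ and $s$-concave for some $s<\infty$ [LT, Section 1.f]. It then has an equivalent lattice norm for which both constants are one [LT, 1.d.8].

We need two further results. The Maurey–Pisier theorem [MP] says that an infinite dimensional space $Y$ contains $(1+\varepsilon)$-isomorphic copies of $\ell^n_{p_Y}$ for all $n$ and $\varepsilon>0$. Heinävaara's theorem [H] says that every two dimensional real subspace of $S_p$ is isometric to a subspace of an $L_p$-space.

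## 1. Bregman divergences and Laplace transforms

Our conditions obviously pass to subspaces. They also pass to quotients.

**Lemma 1.1.** *Let $V$ be convex and Gateaux differentiable on a Banach space $Z$, and let $Q:Z\to\mathbb R^n$ be a linear surjection. Assume that $\bar V(y)=\min\{V(x):Qx=y\}$ is attained for all $y$. Then $\bar V$ is convex and differentiable. If $D_V(x,tu)\le A\,D_V(x,u)$ for all $x,u$, then the same inequality holds for $\bar V$.*

**Proof.** Convexity is clear. Let $x$ be a minimizer for $y$. Then $V'(x)$ vanishes on $\ker Q$, so $V'(x)u=\langle\eta,Qu\rangle$ for some $\eta\in\mathbb R^n$. Hence
$$\bar V(y+h)-\bar V(y)-\langle\eta,h\rangle=\min_{Qu=h}D_V(x,u).$$
The right side is nonnegative, and it is $o(|h|)$ along every line through $0$. Thus the convex function $\bar V$ is differentiable at $y$, and the left side equals $D_{\bar V}(y,h)$. Whenever $Qu=h$ we have
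$$D_{\bar V}(y,th)\le D_V(x,tu)\le A\,D_V(x,u).$$
Now take the minimum over such $u$. $\square$

The following transfer principle is the main step.

**Proposition 1.2.** *Let $V:\mathbb R^n\to\mathbb R$ be convex, differentiable and superlinear. Let $0<t<1$ and $A\ge t^2$. If*
$$D_V(x,tu)\le A\,D_V(x,u)\qquad(x,u\in\mathbb R^n),\tag{1}$$
*then*
$$A\,L_V(\theta)\le L_V\Big(\frac At\,\theta\Big)\qquad(\theta\in\mathbb R^n).\tag{2}$$

**Proof.** Assume first that $\nabla V$ is Lipschitz. Fix $T>0$ and let $\mu_T$ be the probability measure with density proportional to $\exp(-V(x)-|x|^2/2T)$. The functional
$$J(v)=\mathbb E\Big[V\Big(\beta_T+\int_0^Tv_\tau\,d\tau\Big)+\frac12\int_0^T|v_\tau|^2d\tau\Big]$$
is differentiable and strongly convex on $\mathcal H$, so it has a minimizer $v^0$. Put
$$X=\beta_T+\int_0^Tv^0_\tau\,d\tau,\qquad U_w=\int_0^Tw_\tau\,d\tau\quad(w\in\mathcal H).$$
The first variation at $v^0$ vanishes:
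$$\mathbb E\Big[\langle\nabla V(X),U_w\rangle+\int_0^T\langle v^0_\tau,w_\tau\rangle\,d\tau\Big]=0 .$$
Consequently
$$I(w):=J(v^0+w)-J(v^0)=\mathbb E\,D_V(X,U_w)+\frac12\,\mathbb E\int_0^T|w_\tau|^2d\tau .$$
By (1) and $t^2\le A$,
$$I(tw)\le A\,I(w).\tag{3}$$

We apply $(*)$ to $f=V$ and to $f=V-\langle\theta,\cdot\rangle$, both of which are bounded below, and subtract:
$$\Lambda_T(\theta):=\log\int e^{\langle\theta,x\rangle}d\mu_T(x)-\langle\theta,\mathbb EX\rangle=\sup_{w\in\mathcal H}\big\{\langle\theta,\mathbb EU_w\rangle-I(w)\big\}.$$
The choice $w=0$ shows that the smooth function $\Lambda_T$ is nonnegative. It vanishes at $0$, so $\nabla\Lambda_T(0)=0$. This means that $\mathbb EX$ is the barycenter of $\mu_T$, and $\Lambda_T$ is the centered logarithmic Laplace transform of $\mu_T$. Testing the supremum with $tw$ and using (3), we get
$$\Lambda_T\Big(\frac At\theta\Big)\ge\sup_w\big\{A\langle\theta,\mathbb EU_w\rangle-A\,I(w)\big\}=A\,\Lambda_T(\theta).$$
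As $T\to\infty$, dominated convergence gives (2).

For general $V$ consider
$$V_\varepsilon(y)=\min_{x+z=y}\Big\{V(x)+\frac{|z|^2}{2\varepsilon}\Big\}.$$
This function is convex and superlinear, and its gradient is $1/\varepsilon$-Lipschitz. Since $A\ge t^2$, the function $(x,z)\mapsto V(x)+|z|^2/2\varepsilon$ satisfies (1). By Lemma 1.1 so does $V_\varepsilon$. Hence (2) holds for $V_\varepsilon$. As $\varepsilon\downarrow0$ we have $V_\varepsilon\uparrow V$, and dominated convergence completes the proof. $\square$

**Corollary 1.3.** *Let $V:\mathbb R^n\to\mathbb R$ be convex, differentiable and superlinear, and let $X$ have density proportional to $e^{-V}$.*

*i) $(Q_\kappa)$ implies $L_V(\theta)\le\frac\kappa2\operatorname{Var}\langle\theta,X\rangle$ for all $\theta$.*

*ii) $(P_{r,C})$ implies that $X-\mathbb EX$ is $\psi_r$ with constant $c\,C^{1/r}$.*

**Proof.** i) Take $A=\kappa t^2/(1-t)^2$ and let $t\to0$. Then $A/t\to0$, so (2) and Taylor's formula give
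$$L_V(\theta)\le\frac1A\,L_V\Big(\frac At\theta\Big)=\frac{A}{2t^2}\big(\operatorname{Var}\langle\theta,X\rangle+o(1)\big)\longrightarrow\frac\kappa2\operatorname{Var}\langle\theta,X\rangle .$$

ii) Let $Z=\langle\theta,X-\mathbb EX\rangle$ have variance one. Given $k\ge2$, choose $t=(Ck)^{-1/r}$, so that $A=Ct^r=1/k$. Put $\lambda=c_0kt$. By (2) and Borell's lemma,
$$L_V(\pm\lambda\theta)\le k\,L_V(\pm c_0\theta)\le k .$$
Since $|z|^k\le(k/e\lambda)^k(e^{\lambda z}+e^{-\lambda z})$, we obtain $\|Z\|_k\le2k/\lambda=2c_0^{-1}(Ck)^{1/r}$. $\square$

Condition $(Q_\kappa)$ can be checked infinitesimally.

**Lemma 1.4.** *Let $V$ be convex and differentiable on $\mathbb R^N$ and let $x,u\in\mathbb R^N$. Suppose that all but finitely many points $y$ of the segment $[x,x+u]$ satisfy*
$$\limsup_{h\to0}\frac{D_V(y,hv)}{h^2}\le\kappa\,D_V(y,v)\qquad(v\in\mathbb R^N).\tag{4}$$
*Then the inequality in $(Q_\kappa)$ holds for this pair $x,u$ and all $0<t<1$.*

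**Proof.** We may assume $u\neq0$. The function $g(a)=V(x+au)$ is convex and $C^1$. For $0\le a<1$,
$$D_V(x+au,(1-a)u)=\int_a^1\big(g'(\tau)-g'(a)\big)\,d\tau\le D_V(x,u).$$
Put $M=\kappa(1-t)^{-2}D_V(x,u)$. Applying (4) with $y=x+au$ and $v=(1-a)u$, we see that all but finitely many $a\in(0,t)$ satisfy
$$\limsup_{h\to0}\frac{g(a+h)+g(a-h)-2g(a)}{h^2}\le2M .$$
By Schwarz's criterion, $g(a)-Ma^2$ is concave between the exceptional points. Being $C^1$, it is concave on $[0,t]$. Therefore $D_V(x,tu)=g(t)-g(0)-tg'(0)\le Mt^2$. $\square$

In a lattice, convexity bounds the Bregman divergence from below and concavity bounds it from above. The point is that the same weights occur in both bounds.

**Proposition 1.5.** *Let $Y$ be as in Theorem 2 and let $V(x)=\|x\|^r$.*

*i) If $r=2$, then $V$ satisfies $(Q_{s-1})$.*

*ii) In general, $V$ satisfies $(P_{r,C})$ with $C$ depending only on $r$ and $s$.*

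**Proof.** By uniform smoothness $V$ is $C^1$, so $D_V$ is continuous. The lattice is reflexive, hence order complete. By Freudenthal's theorem, any pair of vectors is a limit of pairs lying in finite dimensional sublattices. We may therefore assume that $Y=\mathbb R^N$ with a $1$-unconditional norm, and that no coordinate of $x$ vanishes.

On the positive orthant define
$$G(z)=\|z^{1/r}\|^r,\qquad H(z)=\|z^{1/s}\|^r,$$
so that $V(y)=G(|y|^r)=H(|y|^s)$. By $r$-convexity $G$ is convex, and it is increasing in each coordinate. By $s$-concavity $H^{s/r}$ is concave, hence so is $H$. Put
$$w_j=x_j\,\partial_jV(x)\ge0,\qquad b_j=\frac{u_j}{x_j},\qquad d_a(b)=\frac{|1+b|^a-1-ab}{a}.$$
We have $\partial_jG(|x|^r)=w_j/(r|x_j|^r)$ and $\partial_jH(|x|^s)=w_j/(s|x_j|^s)$. Comparing $G$ and $H$ with their tangent planes at these points gives
$$\sum_jw_j\,d_r(b_j)\ \le\ D_V(x,u)\ \le\ \sum_jw_j\,d_s(b_j).\tag{5}$$

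i) Here $d_2(b)=b^2/2$, while $d_s(hb)/h^2\to(s-1)b^2/2$ as $h\to0$. So (5) implies (4) with $\kappa=s-1$ at every point without vanishing coordinates. This excludes only finitely many points of $[x,x+u]$, and Lemma 1.4 applies.

ii) We write $\lesssim$ for inequalities up to constants depending only on $r,s$, and $D=D_V(x,u)$. Elementary calculus gives $d_r(b)\gtrsim\min(b^2,|b|^r)$ for all $b$, and $d_s(b)\lesssim b^2$ for $|b|\le8$. In particular,
$$\sum_jw_j\min(b_j^2,|b_j|^r)\lesssim D.\tag{6}$$

*Step 1: the large coordinates.* Let $u_0$ be the restriction of $u$ to $\{j:|b_j|\le8\}$. Put $u_1=u-u_0$ and $z=|u_1/4|^r$. We claim that
$$G(|x|^r+z)-G(|x|^r)\lesssim D.\tag{7}$$
By (5) and (6) we have $D_V(x,-u_0)\lesssim D$. Hence, by convexity,
$$D_V(x,u_1/2)\le\tfrac12D_V(x,u)+\tfrac12D_V(x,-u_0)\lesssim D .$$
If $|b|>8$, then $|1+b/2|\ge1+|b|/4$. Thus $|x+u_1/2|^r\ge|x|^r+z$ coordinatewise. The left side of (7) is therefore at most
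$$V(x+u_1/2)-V(x)=D_V(x,u_1/2)+\frac12\sum_{|b_j|>8}w_jb_j\lesssim D,$$
where we used (6) once more.

*Step 2: scaling.* For $t>1/12$, convexity gives $D_V(x,tu)\le tD\le12\,t^rD$. So let $t\le1/12$. Let $u'$ be the restriction of $u$ to $\{j:t|b_j|\le1\}$, and put $u''=u-u'$.

If $t|b|\le1$, then $t^2b^2\le t^r\min(b^2,|b|^r)$. Hence (5) and (6) yield
$$D_V(x,2tu')\lesssim t^rD .$$
If $t|b|>1$, then $|b|>8$ and $|1+2tb|\le3t|b|$. It follows that $|x+2tu''|^r\le|x|^r+(12t)^rz$ coordinatewise. Since $G$ is increasing and convex and $(12t)^r\le1$, we get from (6) and (7)
$$D_V(x,2tu'')\le(12t)^r\big(G(|x|^r+z)-G(|x|^r)\big)+2\sum_{t|b_j|>1}w_j\,t|b_j|\lesssim t^rD .$$
In the last sum we used $t|b_j|\le t^r|b_j|^r$. Finally,
$$D_V(x,tu)\le\tfrac12D_V(x,2tu')+\tfrac12D_V(x,2tu'')\lesssim t^rD. \qquad\square$$

## 2. Geometric applications

Nothing is lost in passing from $e^{-\|x\|^r}$ to the uniform measure on the ball.

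**Lemma 2.1.** *Let $F=(\mathbb R^n,\|\cdot\|)$ and $r>1$. Let $X$ have density proportional to $e^{-\|x\|^r}$, and let $\xi$ be uniform on $B_F$. If $X$ is $\psi_\alpha$ with constant $b$, then so is $\xi$. If*
$$\mathbb Ee^{\langle\theta,X\rangle}\le\exp\Big(\frac\kappa2\,\mathbb E\langle\theta,X\rangle^2\Big)$$
*for all $\theta$, then the same holds for $\xi$.*

**Proof.** The identity
$$e^{-\|x\|^r}=\int_0^\infty r\rho^{r-1}e^{-\rho^r}\,\mathbf 1_{\rho B_F}(x)\,d\rho$$
shows that $X$ has the law of $R\xi$, where $R>0$ is independent of $\xi$. Put $\tilde X=X/\|R\|_2$. For $k\ge2$,
$$\|\langle\theta,\xi\rangle\|_k=\frac{\|\langle\theta,X\rangle\|_k}{\|R\|_k}\le\|\langle\theta,\tilde X\rangle\|_k ,$$
with equality for $k=2$. This proves the first assertion. Odd moments vanish, so summing the exponential series gives $\mathbb Ee^{\langle\theta,\xi\rangle}\le\mathbb Ee^{\langle\theta,\tilde X\rangle}$. This proves the second. $\square$

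**Proof of Theorem 2.** Let $Z\subset Y$ be a closed subspace and $Q:Z\to F$ a quotient map. Since $Z$ is reflexive,
$$\|y\|_F^r=\min\{\|x\|^r:x\in Z,\ Qx=y\}.$$
By Proposition 1.5 and Lemma 1.1, the function $\|\cdot\|_F^r$ is differentiable and satisfies $(P_{r,C})$. If $r=2$, it satisfies $(Q_{s-1})$. Now apply Corollary 1.3 and Lemma 2.1. $\square$

**Proof of Theorem 1.** Put $r=\min(p,2)$ and $s=\max(p,2)$. Every $L_p$-space is $r$-convex and $s$-concave with constants one, so Theorem 2 covers the commutative case.

Conditions $(Q_\kappa)$ and $(P_{r,C})$ involve only two vectors at a time. By Heinävaara's theorem, $\|\cdot\|_{S_p}^r$ therefore satisfies them with the same constants as $\|\cdot\|_{L_p}^r$. The space $S_p$ is reflexive and smooth, and the proof of Theorem 2 applies unchanged. $\square$

**Remark 2.2.** The order $\sqrt p$ is attained by subspaces of $L_p$. Let $m=\lfloor p\rfloor\ge2$ and equip $\mathbb R^m$ with the norm
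$$\|x\|=\Big(\mathbb E\Big|\sum_{i=1}^m\varepsilon_ix_i\Big|^p\Big)^{1/p},$$
where the $\varepsilon_i$ are independent signs. Let $K$ be the unit ball and $\xi$ uniform on $K$. Since $\|x\|\ge2^{-m/p}\sum|x_i|\ge\frac12\sum|x_i|$, symmetry gives $\mathbb E|\xi_1|\le2/m$. By Borell's lemma, $\|\xi_1\|_2\le c/m$.

On the other hand, $K$ contains $\frac34e_1+\frac14K$, and $x_1\ge\frac12$ on this set. Hence $\mathbb P(\xi_1\ge\frac12)\ge4^{-m}$ and $\|\xi_1\|_m\ge\frac18$. So the $\psi_2$ constant of $K$ is at least a universal multiple of $\sqrt p$.

The exponent in Theorem 1 ii) is also optimal. If $\xi$ is uniform on the unit ball of $\ell_p^n$, then $n^{1/p}\xi_1$ has density proportional to $(1-|t|^p/n)_+^{(n-1)/p}$. Its moments converge to those of the density proportional to $e^{-|t|^p/p}$, for which the $L_k$-norm is of order $k^{1/p}$. Thus, for any $1\le p<\infty$, these balls can be uniformly $\psi_\alpha$ only if $\alpha\le p$.

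**Proof of Theorem 3.** i) $\Rightarrow$ ii). By the Maurey–Pisier theorem, $p_Y>1$. Let $1<r<p_Y$. There is an equivalent lattice norm which is $r$-convex and $s$-concave with constants one, for some $2\le s<\infty$. Theorem 2 gives ii) with $\alpha=r$.

ii) $\Rightarrow$ iii) is trivial.

iii) $\Rightarrow$ i). Renorming does not change $p_Y$. Hence $Y$, with the norm from iii), contains almost isometric copies of every $\ell_{p_Y}^n$. In a fixed dimension, the $\psi_\alpha$ inequalities are preserved under convergence of convex bodies. So the unit balls of $\ell_{p_Y}^n$ are uniformly $\psi_\alpha$, and Remark 2.2 gives $\alpha\le p_Y$. In particular $Y$ has nontrivial type, which implies i).

The two arguments together identify both suprema with $p_Y$. $\square$

**Proof of Theorem 4.** Since $V$ is convex and $e^{-V}$ is integrable, $V$ tends to infinity along every ray. Its restriction to each line is therefore a polynomial of even degree at least two. So $V$ is superlinear on each ray and, by convexity, superlinear. Moreover $d=2m+2$ for an integer $m\ge0$. Put
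$$\kappa=\frac{(m+1)(m+2)}2=\frac{d(d+2)}8 .$$

The Jacobi polynomials $P_k(t)=P_k^{(1,0)}(2t-1)$ are orthogonal on $[0,1]$ for the weight $1-t$, and
$$P_k(0)=(-1)^k,\qquad\int_0^1P_k(t)^2(1-t)\,dt=\frac1{2k+2}.$$
Since $\sum_{k=0}^m(2k+2)=2\kappa$, the Cauchy–Schwarz inequality gives
$$q(0)^2\le2\kappa\int_0^1q(t)^2(1-t)\,dt\qquad(\deg q\le m).\tag{8}$$
Equality holds for $q_*=\sum_{k=0}^m(-1)^k(2k+2)P_k$.

Fix $y,v\in\mathbb R^n$. The polynomial $g(t)=\langle\nabla^2V(y+tv)v,v\rangle$ is nonnegative on $\mathbb R$ and has degree at most $2m$. It is therefore a sum of two squares of polynomials of degree at most $m$. By (8),
$$\lim_{h\to0}\frac{D_V(y,hv)}{h^2}=\frac{g(0)}2\le\kappa\int_0^1g(t)(1-t)\,dt=\kappa\,D_V(y,v).$$
Lemma 1.4 gives $(Q_\kappa)$, and Corollary 1.3 i) gives the asserted inequality.

For sharpness, define $W$ on $\mathbb R$ by $W''=q_*^2$ and $W(0)=W'(0)=0$. It is a strictly convex polynomial of degree $d$, and equality in (8) reads $W''(0)=2\kappa W(1)$. Take $V=NW$ and $\theta=2NW(1)$, and let $N\to\infty$. Laplace's method gives $\mathbb EX\to0$, $N\operatorname{Var}X\to1/W''(0)$, and
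$$\frac{L_V(\theta)}N\longrightarrow\sup_x\{2W(1)x-W(x)\}\ge W(1).$$
At the same time,
$$\frac1N\cdot\frac\kappa2\,\theta^2\operatorname{Var}X\longrightarrow\frac{2\kappa W(1)^2}{W''(0)}=W(1).$$
So $\kappa$ cannot be replaced by a smaller number. $\square$

Finally we pass from linear to arbitrary functions. The main theorem of the preprint [O] can be stated as follows. If $X$ has a centered log-concave density and $\mathbb Ee^{\langle\theta,X\rangle}\le e^{a^2|\theta|^2/2}$ for all $\theta$, then
$$\operatorname{Ent}f(X)^2\le c\,a^2\,\mathbb E|\nabla f(X)|^2$$
for all smooth compactly supported $f$. Our theorems supply its hypothesis. Together with Herbst's argument this gives

**Corollary 2.3.** *Let $X$ be a random vector in $\mathbb R^n$ whose covariance matrix is the identity. Assume one of the following.*

*a) $X$ is uniform on the unit ball of a quotient of a subspace of $L_p$ or $S_p$, $2\le p<\infty$, and $\kappa=p-1$.*

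*b) $X$ is uniform on the unit ball of a quotient of a subspace of a lattice which is $2$-convex and $s$-concave with constants one, $2\le s<\infty$, and $\kappa=s-1$.*

*c) $X$ has density $e^{-V}$ with $V$ a convex polynomial of degree $d$, and $\kappa=d(d+2)/8$.*

*Then $\operatorname{Ent}f(X)^2\le c\,\kappa\,\mathbb E|\nabla f(X)|^2$ for all smooth compactly supported $f$. Moreover, every $1$-Lipschitz function $f$ satisfies*
$$\mathbb P\big(|f(X)-\mathbb Ef(X)|\ge t\big)\le2\exp\Big(-\frac{t^2}{c\,\kappa}\Big)\qquad(t>0).$$

## References

[BK] K. Balasubramanian, S. Kasiviswanathan, *A dimension-free bound on the Poincaré constant of isotropic log-concave measures*, arXiv:2610.07728.

[BGMN] F. Barthe, O. Guédon, S. Mendelson, A. Naor, *A probabilistic approach to the geometry of the $\ell_p^n$-ball*, Ann. Probab. 33 (2005).

[Bi] P. Bizeul, *On the log-Sobolev constant of log-concave vectors*, arXiv:2306.12997.

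[BKL] P. Bizeul, B. Klartag, J. Lehec, *Presenting a proof of the Kannan–Lovász–Simonovits conjecture*, arXiv:2610.05474.

[Bor] C. Borell, *Diffusion equations and geometric inequalities*, Potential Anal. 12 (2000).

[BD] M. Boué, P. Dupuis, *A variational representation for certain functionals of Brownian motion*, Ann. Probab. 26 (1998).

[Bou] J. Bourgain, *On the isotropy-constant problem for "PSI-2"-bodies*, in: Lecture Notes in Math. 1807, Springer, 2003.

[Ch] W.-K. Chen, *A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses*, arXiv:2311.08351.

[C] D. Cordero-Erausquin, *Transport inequalities for log-concave measures, quantitative forms, and applications*, Canad. J. Math. 69 (2017).

[CM] D. Cordero-Erausquin, B. Maurey, *Some extensions of the Prékopa–Leindler inequality using Borell's stochastic approach*, arXiv:1512.05131.

[H] O. Heinävaara, *Tracial joint spectral measures*, arXiv:2310.03227.

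[J] M. Junge, *Hyperplane conjecture for quotient spaces of $L_p$*, Forum Math. 6 (1994).

[KL] B. Klartag, J. Lehec, *Affirmative resolution of Bourgain's slicing problem using Guan's bound*, Geom. Funct. Anal. 35 (2025).

[KM] B. Klartag, E. Milman, *On volume distribution in 2-convex bodies*, arXiv:math/0604594.

[L] J. Lehec, *On the stochastic proof of the Blaschke–Santaló inequality*, arXiv:2512.08454.

[LM] B. Letwin, D. Mikulincer, *Dimension-free Gaussian tail estimates for linear functionals on convex bodies*, arXiv:2605.10939.

[LT] J. Lindenstrauss, L. Tzafriri, *Classical Banach Spaces II*, Springer, 1979.

[MP] B. Maurey, G. Pisier, *Séries de variables aléatoires vectorielles indépendantes et propriétés géométriques des espaces de Banach*, Studia Math. 58 (1976).

[O] OpenAI, *A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures*, preprint, September 2026, github.com/openai/math.

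[P] G. Paouris, *$\Psi_2$-estimates for linear functionals on zonoids*, in: Lecture Notes in Math. 1807, Springer, 2003, 211–222.

2020 Mathematics Subject Classification: 52A23, 46B42, 46B09, 60E15.

Key words: $\psi_2$-body, quotient of $L_p$, Banach lattice, Schatten class, convex polynomial.
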